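\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\title{\textbf{On the dihedral angles of hyperbolic polyhedra in dimension $3$: universality in the compact case and in the Fuchsian case}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{The}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Def}{Definition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\maketitle

\paragraph{Abstract.}
The dihedral angles of non-obtuse, of ideal and of hyperideal polyhedra in $\HH^3$ are characterized by linear inequalities. We show that for compact polyhedra this picture gives way to universality as soon as an angle may exceed $\pi/2$, by however little. Every basic open semialgebraic set defined over $\mathbf Z$ is, up to a factor $\R^m$, homeomorphic to the space of compact convex polyhedra of some simple combinatorial type with some angles prescribed, all angles being less than $\pi/2+\varepsilon$. Deciding whether a polyhedron exists with given angles, up to a fixed tolerance, is complete for the existential theory of the reals. The universality theorem extends to Fuchsian polyhedra.

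\paragraph{Résumé.}
Nous montrons que les inégalités linéaires d'Andreev font place à un phénomène d'universalité dès qu'un angle dièdre peut dépasser $\pi/2$. Tout ouvert semi-algébrique de base défini sur $\mathbf Z$ est, à un facteur $\R^m$ près, l'espace des polyèdres hyperboliques compacts d'une combinatoire donnée dont certains angles sont prescrits. Le problème d'existence à tolérance fixée est $\exists\R$-complet. L'universalité s'étend au cas fuchsien.

\tableofcontents

\section{Introduction}

This article concerns the existence of convex polyhedra in $\HH^3$ with given dihedral angles. Once a combinatorial type is chosen, a classification by angles has to answer two questions.
\begin{itemize}
\item Uniqueness: do the angles determine the polyhedron?
\item Existence: which families of angles occur?
\end{itemize}
The second question has been settled for non-obtuse polyhedra, for ideal polyhedra and for hyperideal polyhedra. Each time, the answer is a convex set given by linear inequalities. For compact polyhedra with obtuse angles only special cases are known. We show that there is an intrinsic reason for this: the sets to be described contain, as coordinate slices, all basic open semialgebraic sets up to stabilization.

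\subsection{Main results}

All angles are interior dihedral angles unless stated otherwise. We encode a simple combinatorial type by its dual, a simplicial triangulation $T$ of the sphere. The vertices, edges and triangles of $T$ correspond to the faces, edges and vertices of the polyhedron.

\begin{Def}
We write $\cA(T)$ for the set of angle vectors of compact convex polyhedra of type $T$ in $\HH^3$. A \emph{labelling} $\lambda$ prescribes angles on some edges of $T$; the other edges are \emph{free}. The slice $\cA(T,\lambda)$ consists of the vectors of $\cA(T)$ that extend $\lambda$. The space of the corresponding marked polyhedra, up to isometry, is $\cP(T,\lambda)$.
\end{Def}

We first recall the known results. The model for all of them is Andreev's theorem \cite{And}, which we quote in the form of \cite{RHD}. A $4$-cycle of $T$ is \emph{prismatic} if no two of its edges belong to a common triangle.

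\begin{The}[Andreev]\label{andreev}
Suppose that $T$ has at least six vertices. A vector of angles in $(0,\pi/2]$ belongs to $\cA(T)$ if and only if its sum is greater than $\pi$ on every triangle, less than $\pi$ on every other $3$-cycle, and less than $2\pi$ on every prismatic $4$-cycle.
\end{The}

Rivin \cite{Riv} for ideal polyhedra, and Bao and Bonahon \cite{BB} for hyperideal ones, found linear characterizations with no restriction on the angles. Rousset \cite{Rou} reproved the hyperideal result by truncation and extended it to Fuchsian polyhedra. We will use the following case of his theorem.

\begin{The}[Rousset]\label{rousset}
Let $T$ be a simplicial triangulation of a closed orientable surface of genus at least $2$, with exterior angles in $(0,\pi)$ on its edges. Suppose that their sum exceeds $2\pi$ on every contractible simple cycle. Suppose also that it exceeds $\pi$ on every simple path which joins two vertices of a triangle, is homotopic to a path in the boundary of this triangle, and is not contained in this boundary. Then there is a strictly hyperideal Fuchsian polyhedron of type $T$ with these exterior angles.
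\end{The}

For compact polyhedra, Rivin and Hodgson \cite{RH} work with the dual metric instead of the angles.

\begin{The}[Rivin and Hodgson]\label{rh}
A marked compact convex polyhedron in $\HH^3$ is determined up to isometry by its marked dual metric.
\end{The}

For a simple type, the dual metric is glued from spherical triangles whose sides are the exterior angles. So the angle map is injective. The polyhedra of type $T$ form a manifold whose dimension is the number of edges. By invariance of domain, $\cA(T)$ is open and
$$\cP(T,\lambda)\cong\cA(T,\lambda).$$
Uniqueness for all combinatorial types, the hyperbolic Stoker conjecture, is the subject of a recent preprint of Li and Xiang \cite{LX}. We do not use it.

Much less is known about existence. D\'{\i}az showed that $\cA(T)$ need not be convex \cite{D1}, and described it for the iterated truncations of the tetrahedron \cite{D2}. Zhou \cite{Z} extended Andreev's theorem to a subclass of polyhedra with obtuse angles.

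A \emph{basic open set} is a set $S=\{p_1>0,\dots,p_r>0\}\subset\R^k$, where the $p_j$ are polynomials with integer coefficients. Our main result is the following.

\begin{The}[Universality]\label{main}
For every $\varepsilon>0$ there is a set $\Theta\subset(0,\pi/2+\varepsilon)$ of eight angles with algebraic cosines, only one of them obtuse, with the following property. For every basic open set $S$ there are a triangulation $T$ and a labelling $\lambda$ with values in $\Theta$ such that
$$\cP(T,\lambda)\ \text{is homeomorphic to}\ S\times\R^m\quad\text{for some } m.$$
In every polyhedron of $\cP(T,\lambda)$ the free angles are acute. If the $p_j$ have degree at most $2$, then $(T,\lambda)$ can be computed in polynomial time.
\end{The}

Recall that $\exists\R$ is the class of decision problems that reduce in polynomial time to the solvability of a system of real polynomial equations and inequalities. It contains NP.

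\begin{Cor}\label{cor}
Every finite simplicial complex is homotopy equivalent to some $\cP(T,\lambda)$ in which all angles are less than $\pi/2+\varepsilon$. For labellings with values in $\Theta$, deciding whether $\cP(T,\lambda)$ is non-empty is $\exists\R$-complete.
\end{Cor}

The difficulty remains when every angle is given, up to a fixed error.

\begin{The}[Angles with a tolerance]\label{tol}
For every $\varepsilon>0$ there are $\rho>0$ and a finite set $\Theta'\subset(\rho,\pi/2+\varepsilon-\rho)$ for which the following problem is $\exists\R$-complete. Given $T$ and an angle $\theta_e\in\Theta'$ on every edge $e$, decide whether some compact convex polyhedron of type $T$ has its angle in $[\theta_e-\rho,\theta_e+\rho]$ for every $e$.
\end{The}

For $\varepsilon=0$, Theorem \ref{andreev} makes the corresponding sets of angles convex and the existence problems linear programs. Andreev's bound $\pi/2$ is thus an exact threshold, both for topology and for complexity.

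\begin{The}[Fuchsian case]\label{fuchs}
Fix a genus at least $2$. For every basic open set $S$, some slice $\cA(T,\lambda)$ of the set of angles of compact Fuchsian polyhedra of this genus, with $\lambda$ taking values in $\Theta$, is homeomorphic to $S\times\R^m$ for some $m$.
\end{The}

These statements follow the pattern of Mn\"ev's theorem \cite{M} and of its version for $4$-polytopes \cite{RZ}. In dimension $3$ the combinatorics alone gives no universality, by Steinitz's theorem. Here it comes from the angles. The proof has three steps.
\begin{itemize}
\item A small polyhedron with one obtuse angle imposes a non-linear inequality on three neighbouring angles (Section 2).
\item This inequality and linear ones encode any basic open set, by a system that can be drawn in the plane (Section 3).
\item The linear inequalities of such a system can be made into those of Andreev (Section 4).
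\end{itemize}
The Fuchsian case is treated in Section 5.

Several ideas come from earlier work. Truncation of hyperideal vertices is used as in \cite{BB,Rou}. Our small polyhedron is a truncated tetrahedron, so it belongs to the family studied in \cite{D2}, and we construct it from the signs of cofactors as in \cite{U}. Miltzow and Schmiermann \cite{MS} showed, by Taylor expansion at a small scale, that addition together with one convex and one concave inequality is $\exists\R$-hard. We need a variant with strict inequalities only, which keeps track of the homeomorphism type, and we prove it in full. Crossings are removed by additions, as in \cite{DKMR,LMM}.

\section{Constraints on the dihedral angles}

This section contains the hyperbolic geometry that we need. We regard $\HH^3$ as the future unit hyperboloid of Minkowski space. A face $F$ has an outward unit normal $n_F$, and the polyhedron lies in $\{\ip{\cdot}{n_F}\le0\}$. Two faces meeting at the angle $\alpha$ satisfy $\ip{n_F}{n_{F'}}=-\cos\alpha$. The link of a vertex is a spherical triangle, so
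\begin{equation}\label{vertex}
\text{the angle sum on every triangle of $T$ is greater than $\pi$.}
\end{equation}

\subsection{Caps}

\begin{Def}
A \emph{cap} is a triangular face whose three dihedral angles are at most $\pi/2$. It is a \emph{right cap} if they all equal $\pi/2$. To \emph{cap} a triangle of a triangulation is to insert a vertex in it, joined to the three corners by edges labelled $\pi/2$.
\end{Def}

Andreev's inequality for $3$-cycles can fail when there are obtuse angles. The next lemma recovers it with no assumption on the remaining angles.

\begin{Lem}\label{circuit}
Let $P$ be a polyhedron of type $T$. If a $3$-cycle $F_1F_2F_3$ has a cap strictly on each of its two sides, then its angle sum is less than $\pi$.
\end{Lem}

\paragraph{Proof.}
Let $n_i$ be the normal of $F_i$, and let $q_i$ be an interior point of the edge common to the two other faces. Then $\ip{q_i}{n_i}<0$, and $\ip{q_i}{n_j}=0$ for $j\ne i$. Hence the $n_i$ are independent. If $p$ spans their orthogonal complement, then $(q_1,q_2,q_3,p)$ is a basis.

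Suppose that $p$ is spacelike. The projections of the $q_i$ to $p^\perp$ are the vertices of a hyperbolic triangle whose sides have outward normals $n_1,n_2,n_3$. Its angles are the three dihedral angles, so their sum is less than $\pi$.

Otherwise we take $p$ future-directed and derive a contradiction. Every point of $P$ can be written $\sum t_iq_i+tp$ with $t_i\ge0$. The plane $t=0$ cuts $P$ along the triangle $q_1q_2q_3$, which meets no face other than the $F_i$. The boundary of this triangle separates the two sides of the cycle. Both signs of $t$ occur on the edge through $q_1$, so $t>0$ on one side.

Let $F$ be a face on that side. At a point of $F$ we have
$$0=\sum t_i\ip{q_i}{n_F}+t\ip{p}{n_F},\qquad \ip{q_i}{n_F}<0,$$
so $\ip{p}{n_F}\ge0$. Take a cap $E$ on that side, and let $m_1,m_2,m_3$ be the normals of its neighbours. Each neighbour is on the same side or is one of the $F_i$. Thus $p$ pairs non-negatively with $n_E$ and with each $m_i$. Since $\ip{m_i}{n_E}\le0$, it also pairs non-negatively with
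$$m_i'=m_i-\ip{m_i}{n_E}\,n_E .$$
The $m_i'$ are outward normals of the sides of the triangle $E$ in its own plane. Write a point $x\in E$ as $\sum c_im_i'$. Pairing with the vertex of $E$ opposite to the $i$-th side gives $c_i>0$. Hence $\ip{p}{x}\ge0$. This is impossible, because $x$ is future timelike and $p$ is future causal. $\diamond$

\begin{Lem}\label{capped}
Let $T_0$ be a simplicial triangulation of the sphere with at least six vertices and with acute angles on its edges. Let $\mathcal V$ be a set of triangles. Suppose that the angle sum is greater than $\pi$ on each triangle of $\mathcal V$ and less than $\pi$ on every other $3$-cycle. After capping all triangles outside $\mathcal V$, these angles are realized by a compact polyhedron.
\end{Lem}

\paragraph{Proof.}
We check the conditions of Theorem \ref{andreev}. Each new triangle has two right angles, so its sum exceeds $\pi$. Any two edges at a new vertex lie in a common triangle. So the $3$-cycles that are not triangles, and the prismatic $4$-cycles, avoid the new vertices. The former have sum less than $\pi$ by hypothesis. The latter have four acute angles. $\diamond$

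\begin{Lem}\label{glue}
Let two convex polyhedra each have a right cap, with the same angles on the three edges that leave the cap. They can be glued along these caps into a convex polyhedron. The caps disappear, their neighbours merge in pairs, and the dihedral angles are unchanged.
\end{Lem}

\paragraph{Proof.}
The plane angles of a right cap are the dihedral angles of the edges that leave it. So the two caps are congruent. Make them coincide, with the polyhedra on opposite sides. The neighbouring faces then lie in the same three planes, perpendicular to the cap. Both polyhedra lie in the prism bounded by these planes. A segment from one polyhedron to the other therefore passes through the cap, and the union is convex. $\diamond$

\subsection{The obtuse block}

Let $s>0$ be a small angle with rational sine and cosine. Define $\kappa$ and $\omega\in(\pi/2,\pi)$ by
$$\kappa=\sin s+\tfrac34\tan s,\qquad \cos\omega=-2\kappa .$$
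Since $\omega\to\pi/2$ as $s\to0$, we may assume $\omega<\pi/2+\varepsilon$.

\begin{Def}
To put a \emph{block} in a triangle $ABC$ is to insert a vertex $D$, to label $AD$, $BD$, $CD$ by $\omega$, $\pi/2$, $\pi/3$, and to cap the triangle $BCD$ with a vertex $E$.
\end{Def}

We write the angles of $AB$, $BC$, $CA$ as
$$a=\tfrac\pi2-s+u,\qquad b=s-v,\qquad c=\tfrac\pi2-s+w .$$
Put
$$f=\tfrac34\cos a+\cos b\,(\cos c-\kappa),\qquad
\cN=\{(u,v,w):\ a,b,c\in(0,\pi),\ f>0\}.$$
The function $f$ vanishes at $u=v=w=0$. As we will see, it detects the collapse of the edge $CD$.

For later use we first allow arbitrary angles $a',b',c'$ on $AD,BD,CD$, and arbitrary angles around $E$. Let $G_0$ be the Gram matrix of $n_B,n_C,n_D$, and put
$$z=\sin^2c'\;n_B+(\cos b+\cos b'\cos c')\,n_C+(\cos b'+\cos b\cos c')\,n_D,$$
$$\tilde f=-\ip{z}{n_A}=\sin^2c'\cos a+(\cos b+\cos b'\cos c')\cos c+(\cos b'+\cos b\cos c')\cos a'.$$
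For $(a',b',c')=(\omega,\pi/2,\pi/3)$ we have $\tilde f=f$.

\begin{Lem}\label{wall}
Suppose that a convex polyhedron contains the combinatorial pattern of a block. If $\det G_0<0$ and $\ip{z}{n_E}\ge0$, then $\tilde f>0$.
\end{Lem}

\paragraph{Proof.}
The coefficients of $z$ form the first row of the adjugate of $G_0$. Hence
$$\ip{z}{n_C}=\ip{z}{n_D}=0,\qquad \ip{z}{n_B}=\det G_0<0,\qquad \ip zz=\sin^2c'\,\det G_0<0.$$
The points of the line carrying the edge $CD$ have the form $tz+p$, with $p$ orthogonal to $n_B,n_C,n_D$, and hence to $z$. On the edge we have $\ip{\cdot}{n_B}<0$, so $t>0$. Thus $z$ is future-directed and represents a point of this line.

Along the line, $\ip{\cdot}{n_E}$ changes sign only at one endpoint of the edge, and $\ip{\cdot}{n_A}$ only at the other. Both are negative inside the edge. So $z$ lies at or beyond the first endpoint, and there $\ip{z}{n_A}<0$. $\diamond$

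\begin{Pro}\label{block}
If $s$ is small enough, there is $\delta_1\in(0,s/3)$ such that the following hold.
\begin{enumerate}
\item In every convex polyhedron that contains a block, $(u,v,w)\in\cN$.
\item If $(u,v,w)\in\cN$ and $|u|,|v|,|w|<\delta_1$, there is a compact polyhedron with six faces which realizes the block with these angles. Its sixth face is a right cap adjacent to $A$, $B$ and $C$.
\end{enumerate}
\end{Pro}

\paragraph{Proof.}
1. The normals $n_B,n_C,n_D$ form a basis of $n_E^\perp$. So $\det G_0<0$ and $\ip{z}{n_E}=0$, and Lemma \ref{wall} applies.

2. Put $y=\cos b$. The prescribed Gram matrix of $A,B,C,D$ is
$$G=\begin{pmatrix}1&-\eta^{T}\\-\eta&G_0\end{pmatrix},\qquad
\eta=\begin{pmatrix}\cos a\\ \cos c\\-2\kappa\end{pmatrix},\qquad
G_0=\begin{pmatrix}1&-y&0\\-y&1&-\frac12\\0&-\frac12&1\end{pmatrix}.$$
We have $\Delta:=\det G_0=\frac34-y^2$, and
$$\operatorname{adj}G_0=\begin{pmatrix}\frac34&y&\frac y2\\ y&1&\frac12\\ \frac y2&\frac12&1-y^2\end{pmatrix},\qquad
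(\operatorname{adj}G_0)\,\eta=\begin{pmatrix}f\\ y\cos a+\cos c-\kappa\\ \frac12(y\cos a+\cos c)-2\kappa(1-y^2)\end{pmatrix}.$$
Let $\sigma=1-\eta^TG_0^{-1}\eta$ and $H=G^{-1}$. Then
$$H_{AA}=\frac1\sigma,\qquad (H_{AB},H_{AC},H_{AD})^T=\frac{(\operatorname{adj}G_0)\,\eta}{\sigma\Delta},$$
and the lower block of $H$ is $G_0^{-1}+G_0^{-1}\eta\eta^TG_0^{-1}/\sigma$.

First take $u=v=w=0$ and let $s\to0$. Then $\eta\to0$, $\sigma\to1$ and $\Delta\to-\frac14$. So $G$ has signature $(3,1)$, and $H_{AA}>0$. The entries $H_{BB},H_{CC},H_{BC},H_{BD},H_{CD}$ have negative limits. The last two entries of $(\operatorname{adj}G_0)\eta$ are $s/4+O(s^3)$ and $s+O(s^3)$, so $H_{AC}$ and $H_{AD}$ are negative. The principal minor of $G$ on $A,B,C$ equals $-\sin^2s\,(1+2\cos s)$, so $H_{DD}>0$.

Fix a small $s$. These signs persist for $|u|,|v|,|w|<\delta_1$ if $\delta_1$ is small, and $f>0$ gives $H_{AB}<0$. Thus all off-diagonal entries of $H$ are negative. Moreover, for $i\neq j$,
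$$H_{ii}H_{jj}-H_{ij}^2<0,$$
because by Jacobi's identity this is a positive $2\times2$ principal minor of $G$ divided by $\det G$.

Choose vectors $n_i$ with Gram matrix $G$, and define $p_i$ by $\ip{p_i}{n_j}=-\delta_{ij}$. Then $\ip{p_i}{p_j}=H_{ij}$. After a global change of sign, $p_B$ and $p_C$ are future timelike. The half-spaces $\ip{\cdot}{n_j}\le0$ cut out the simplicial cone generated by the $p_i$.

For $i\in\{A,D\}$, intersect this cone with the half-space $\ip{\cdot}{p_i}\le0$. This cuts off the generator $p_i$ and no other. It creates the three generators $p_{ij}=H_{ii}p_j-H_{ij}p_i$, for $j\ne i$. For every $k\ne i$,
$$\ip{p_{ij}}{p_k}=H_{ii}H_{jk}-H_{ij}H_{ik}<0 .$$
So the two truncations do not meet. Also $\ip{p_{ij}}{p_{ij}}=H_{ii}\ip{p_{ij}}{p_j}<0$ and $\ip{p_{ij}}{p_B}<0$, so each $p_{ij}$ is future timelike. The truncated cone therefore defines a compact polyhedron.

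The plane $p_A^\perp$ is perpendicular to $B,C,D$ and gives the face $E$. The plane $p_D^\perp$ is perpendicular to $A,B,C$ and gives the sixth face. $\diamond$

\medskip
The boundary of $\cN$ is curved in both senses. This is the source of universality.

\begin{Lem}\label{saddle}
If $s$ is small enough, there is an analytic function $g$ near $(0,0)$ with the following properties.
\begin{enumerate}
\item $g(0,0)=0$, and $g$ is strictly decreasing in each variable.
\item $\mu=-g_{uu}(0,0)$ and $\nu=g_{vv}(0,0)$ are positive rational numbers.
\item For every large integer $M$ and all small enough $\delta>0$,
$$\cN\cap(-\delta,\infty)^3=\{(u,v,w)\in(-\delta,M\delta)^3:\ w<g(u,v)\}.$$
\end{enumerate}
\end{Lem}

\paragraph{Proof.}
Put $g=\arccos\bigl(\kappa-\frac{3\cos a}{4\cos b}\bigr)-\frac\pi2+s$. Near the origin, $f>0$ is equivalent to $w<g(u,v)$. With $\tau=\tan s$, the derivatives at the origin are
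$$g_u=-\frac{3}{4\cos s},\qquad g_v=-\frac{3\tau^2}{4\cos s},$$
$$g_{uu}=-\frac{3\tau}{4\cos s}-\frac{9\tau}{16\cos^2s},\qquad
g_{vv}=\frac{3\tau(1+2\tau^2)}{4\cos s}-\frac{9\tau^5}{16\cos^2s}.$$
This proves 1 and 2.

Let $(u,v,w)\in\cN$ with $u,v,w>-\delta$. For small $\delta$ we have $\cos b>0$ and $\cos c<\kappa$. So $f>0$ forces $\cos a>0$, and it can be written
$$\Phi:=\cos c+\frac{3\cos a}{4\cos b}>\kappa .$$
Where $a$ and $b$ are acute and $c\in(0,\pi)$, the function $\Phi$ decreases in each of $u,v,w$. At the origin it equals $\kappa$ and has three negative partial derivatives. For large $M$ and small $\delta$, it is thus less than $\kappa$ at $(M\delta,-\delta,-\delta)$ and at the two permuted points. Hence $u,v,w<M\delta$, and 3 follows. $\diamond$

\medskip
The angle $s$ is now fixed.

\section{From semialgebraic sets to planar diagrams}

In this section we rewrite a basic open set using only linear inequalities and the relation $\cN$, arranged along a planar graph. No geometry is involved.

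\subsection{Thickenings}

We call $U$ a \emph{thickening} of $V$ if $U$ is homeomorphic to $V\times\R^m$ for some $m\ge0$. This relation is transitive.

\begin{Lem}\label{fibre}
Let $U\subset\R^k\times\R^m$ be open, and let $V$ be its projection to $\R^k$. If the fibres are convex, then $U$ is homeomorphic to $V\times\R^m$.
\end{Lem}

\paragraph{Proof.}
Projecting one coordinate at a time, we may assume $m=1$. A partition of unity gives a continuous section $\sigma$. Let $d$ be the minimum of $1$ and the distance to the complement of $U$. The map
$$(x,y)\mapsto\Bigl(x,\int_{\sigma(x)}^y\frac{dt}{d(x,t)}\Bigr)$$
is continuous. The integral diverges at both ends of each fibre, so the map is a bijection onto $V\times\R$. It is a homeomorphism by invariance of domain. $\diamond$

\subsection{Standard systems}

Consider the even analytic functions
$$h_+(x)=\frac{g(0,x)+g(0,-x)}{\nu},\qquad h_-(x)=-\frac{g(x,0)+g(-x,0)}{\mu}.$$
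Both equal $x^2+O(x^4)$. The point of this definition is that $h_+$ and $-h_-$ are \emph{positive} rational combinations of values of $g$.

We fix a large integer $M$, depending only on $s$. For all small enough $\delta$, Lemma \ref{saddle} holds and $|g(u,v)|<\delta$ whenever $|u|,|v|\le\delta/M$. Moreover, for $0<x\le\delta$,
\begin{equation}\label{taylor}
\Bigl|\Bigl(\frac{h_\pm(x)}{x^2}\Bigr)'\Bigr|\le Mx,\qquad
0<h_-(x)<x,\qquad h_-'(x)>0,\qquad
\Bigl(\frac{h_-(h_-(x))}{x^2}\Bigr)'\ge x .
\end{equation}
The value of $\delta$ will be chosen in Section 4, independently of $S$.

\begin{Def}
Let $X_1,\dots,X_n$ be variables. A \emph{literal} is one of $\pm X_i$, $0$, $-\delta$. A \emph{standard system} is a finite set of constraints of two kinds:
\begin{itemize}
\item $L+L'+L''<0$, where $L,L',L''$ are literals, possibly repeated;
\item $(X_i,X_j,X_k)\in\cN$.
\end{itemize}
It must contain the constraints $\pm X_i-\delta+0<0$ for every $i$.
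\end{Def}

\begin{Pro}\label{standard}
For every basic open set $S$, there is a standard system whose solution set is a thickening of $S$. For polynomials of degree at most $2$ it can be computed in polynomial time.
\end{Pro}

\paragraph{Proof.}
We use Lemma \ref{fibre} repeatedly.

\emph{Step 1: quadratic forms.} Write each variable as a difference of two positive variables. Suppose that an inequality contains a monomial of degree at least $3$, divisible by $x_ix_j$. In that monomial, replace $x_ix_j$ by a new variable $y>0$. Add the condition $y<x_ix_j$ if the coefficient of the monomial is positive, and $y>x_ix_j$ if it is negative. The possible values of $y$ form an interval, which is non-empty exactly over the previous set.

After finitely many such steps all degrees are at most $2$. Homogenizing with one more positive variable, we obtain a thickening of $S$ of the form
$$\Omega=\{x\in(0,\infty)^n:\ Q_j(x)>0\ \text{for all } j\},$$
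where the $Q_j$ are integral quadratic forms.

\emph{Step 2: replacing squares by $h_\pm$.} Put $t=x_1+\dots+x_n$. Write $Q_j=\sum_kc_{jk}\ell_k^2$ with rational coefficients, where $\ell_k$ runs over the forms $x_i$ and $x_i+x_{i'}$, $i<i'$. On the positive orthant, $0<\ell_k\le t$. Choose an integer $N>M\max_j\sum_k|c_{jk}|$, and put
$$\tilde Q_j(x,r)=\sum_{c_{jk}>0}c_{jk}\,h_+(\ell_k(x))+\sum_{c_{jk}<0}c_{jk}\,h_-(\ell_k(x))-N\,h_-(r).$$
Let $\tilde\Omega$ be the set of $x\in(0,\infty)^n$ such that $t<\delta/M$ and $\tilde Q_j(x,h_-(t))>0$ for all $j$. We claim that $\tilde\Omega$ is homeomorphic to $\Omega$.

Write $x=t\xi$, with $\xi$ in the open standard simplex. By (\ref{taylor}), for $0<t<\delta/M$,
$$\frac{\partial}{\partial t}\Bigl(t^{-2}\tilde Q_j\bigl(t\xi,h_-(t)\bigr)\Bigr)\le Mt\sum_k|c_{jk}|\,\ell_k(\xi)^4-Nt<0 .$$
The function being differentiated tends to $Q_j(\xi)$ as $t\to0$. So the ray through $\xi$ meets $\tilde\Omega$ in an interval, which is non-empty exactly when $\xi\in\Omega$. Both $\tilde\Omega$ and $\Omega$ are therefore products of the same subset of the simplex with $\R$.

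Now make $r$ a variable, and consider the system
\begin{equation}\label{rsys}
x_i>0,\qquad t<\delta/M,\qquad 0<r<\delta/M,\qquad r-h_-(t)>0,\qquad \tilde Q_j(x,r)>0 .
\end{equation}
Since $h_-$ is increasing and $0<h_-(t)<t$, its solution set projects onto $\tilde\Omega$ with intervals as fibres.

\emph{Step 3: isolating $\cN$.} The non-linear terms in (\ref{rsys}) are values $g(\ell,\ell')$, where $\ell,\ell'$ are linear forms of absolute value less than $\delta/M$. They all occur with positive rational coefficients on the greater side of an inequality. Replace each of them by a new variable $w\in(-\delta,\delta)$, subject to $w<g(\ell,\ell')$. The fibres are convex, and non-empty exactly over the solutions of (\ref{rsys}).

Then replace $w<g(\ell,\ell')$ by
$$u>\ell,\qquad v>\ell',\qquad (u,v,w)\in\cN,$$
with new variables $u,v\in(-\delta,\delta)$. Since $g$ is decreasing, we can eliminate $u$ and then $v$, with intervals as fibres, and recover the previous condition.

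\emph{Step 4: three terms per inequality.} All variables now lie in $(-\delta,\delta)$. Take a linear inequality other than these bounds. Clear denominators and divide by a large power of $2$. It becomes $\sum q_iL_i<0$, where the $L_i$ are literals and the $q_i$ are positive dyadic numbers with sum less than $1$.

Using the binary expansions of the $q_i$, compute the left side by halvings and additions. All intermediate values lie in $(-\delta,\delta)$. Give each of them a new variable $Y\in(-\delta,\delta)$. Impose $Y'-Y-Y<0$ for a halving of $Y'$, and $Y'+Y''-Y<0$ for an addition. Impose $Y+0+0<0$ on the last variable.

These constraints force each $Y$ to exceed the exact value, and they allow it to be arbitrarily close to this value. So the fibres are convex, and non-empty exactly when $\sum q_iL_i<0$. The resulting system is standard.

The numbers $\mu,\nu,M$ are fixed rationals. For quadratic input, every step takes polynomial time. $\diamond$

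\subsection{Planar diagrams}

In a polyhedron an edge has only two endpoints, and the edges form a planar graph. So we must limit the number of occurrences of a variable, and we must remove crossings.

\begin{Def}
A \emph{diagram} is a finite connected graph without loops, whose edges are called \emph{wires}. Its nodes are of five kinds:
\begin{itemize}
\item a \emph{sum} has three variables, with $x+y+z<0$;
\item a \emph{fork} has three variables, with $x<y$ and $x+y+z<0$;
\item a \emph{curved node} has three variables, with $(u,v,w)\in\cN$;
\item a \emph{joint} has one variable and no constraint;
\item a \emph{source} carries the constant $0$ or $-\delta$.
\end{itemize}
A wire joins two of these variables or constants, $x$ and $x'$, and imposes one of the four inequalities $\pm x<\pm x'$. A joint has two wires and a source has one. Each variable of the other nodes has at most one wire.
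\end{Def}

\begin{Pro}\label{planar}
From a standard system one can construct, in polynomial time, a diagram drawn in the plane without crossings, whose solution set is a thickening of that of the system. In every solution all variables have absolute value at most $KM\delta$, where $K$ is an absolute constant.
\end{Pro}

\paragraph{Proof.}
\emph{Splitters.} Let $x,y_1,y_2$ be signed variables. Take two forks $(p,q,r)$ and $(p',q',r')$, and the wires
$$x<p,\qquad q<y_1,\qquad -r<r',\qquad -y_2<p'.$$
These constraints imply $x<p<q<y_1$ and
$$2x<p+q<-r<r'<-p'-q'<2y_2 .$$
Conversely, suppose that $x<y_1$ and $x<y_2$. We can satisfy them by taking $p,q$ just above $x$, then $-r,r'$ just above $p+q$, and $p',q'$ just above $-y_2$.

So this \emph{splitter} expresses exactly the conditions $x<y_1$ and $x<y_2$. If $x,y_1,y_2$ are bounded by $B$ in absolute value, then its internal variables are bounded by $3B$. It is a tree with three outgoing wires, and it can be drawn with these wires in either cyclic order.

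\emph{A diagram with crossings.} Take a joint for each $X_i$, a source for each of the two constants, and a sum or a curved node for each constraint. For each occurrence of a literal $L$ in a constraint, impose $L<p$, where $p$ is the corresponding variable of the node. This is done by a binary tree of splitters and joints rooted at $L$. The two wires of the joint $X_i$ are the roots for $X_i$ and for $-X_i$. The bounds $\pm X_i-\delta+0<0$ ensure that all these roots are used and that the graph is connected.

Fix the $X_i$ and the variables of the curved nodes. The remaining constraints are linear. They can be solved exactly when the linear constraints of the standard system hold and $L<p$ for each variable $p$ of a curved node. In particular, these $p$ exceed $-\delta$. By Lemma \ref{saddle}, we can then eliminate them one at a time. Each fibre is an interval, and it is non-empty exactly when the constraint holds with $p$ replaced by $L$. So we have a thickening of the solution set of the system.

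The variables of the sums exceed $-\delta$, so they are less than $2\delta$. Those of the curved nodes lie in $(-\delta,M\delta)$. A joint in a tree lies between the root and a leaf. Hence all variables are bounded by an absolute multiple of $M\delta$.

\emph{Removing the crossings.} Draw the diagram in the plane with finitely many simple crossings between wires, at most quadratically many. Subdivide the wires by joints so that each wire has at most one crossing. The variable of each new joint lies between the signed values at the ends of the original wire.

Let the wires $x<x'$ and $y<y'$ cross, where the letters denote signed variables or constants. Replace them by three new variables $X,Y,Z$ and the conditions
$$x<X,\qquad y<Y,\qquad X+Y-Z<0,\qquad Z-Y-x'<0,\qquad Z-X-y'<0 .$$
These imply $x<X<x'$ and $y<Y<y'$. Conversely, for any such $X$ and $Y$, a value of $Z$ just above $X+Y$ satisfies them.

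Each of $X,Y,Z$ occurs three times, not always with the same sign. So each is realized by a joint and one splitter. To draw the result, place $X$, the first sum, $Y$, the second sum, $Z$ and the third sum around a hexagon, in this order. Join $Z$ to the first sum through the inside. The wires from $x,y,x',y'$ arrive from the outside at $X$, at $Y$, at the second sum and at the third sum. This is their original cyclic order, so no crossing remains.

All the new constraints are linear, so we obtain a thickening. The new variables are bounded by an absolute multiple of the bound for $x,y,x',y'$. The crossings are treated independently of one another, so this factor is lost only once. $\diamond$

\section{Universality for compact polyhedra}

We now turn a planar diagram into a labelled triangulation, in such a way that its variables become dihedral angles. Fix a small rational multiple $\delta$ of $\pi$ for which Section 3 applies and $KM\delta<\delta_1$. The eight angles of Theorem \ref{main} are
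$$\Theta=\Bigl\{\frac\pi2,\ \frac\pi3,\ \frac\pi4,\ \frac\pi3-\delta,\ \frac\pi6+s,\ \frac\pi6+\frac s2,\ \frac\pi2-\frac s2,\ \omega\Bigr\}.$$

\subsection{The triangulation of a diagram}

\paragraph{The surface $\Sigma$.}
Replace each node with three variables by a triangle, with one side for each variable. Replace each joint and each source by a segment. Replace each wire by a \emph{strip} with vertices $z_0,\dots,z_{l+1}$ and triangles $z_{i-1}z_iz_{i+1}$, $1\le i\le l$, where $l\in\{9,10\}$. The edges $z_iz_{i+1}$, $0\le i\le l$, are the \emph{rungs} of the strip. Its other edges are its \emph{outer edges}.

Glue the first and last rungs to the edges that represent the two ends of the wire, following the planar drawing. The result is a connected planar surface $\Sigma$, with all its vertices on the boundary.

The two ends of a strip are at distance at least $4$ in the strip. So a closed path of length at most $3$ stays in one strip, or near one node. In both cases it lies in a triangulated disc without interior vertices. It follows that $\Sigma$ is simplicial and that each of its $3$-cycles is a triangle.

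Cone off every boundary component of $\Sigma$ from a new vertex. This gives a simplicial triangulation of the sphere. Label the cone edges $\pi/4$, and cap all the cone triangles.

\paragraph{Base angles.}
Each rung, and each edge that represents a variable or a constant, receives a \emph{base angle}. It is $\pi/3$, with two exceptions:
\begin{itemize}
\item the sides $AB,BC,CA$ of a curved node, which represent $u,v,w$, have base angles $\pi/2-s$, $s$, $\pi/2-s$;
\item the rung that follows such a side $BC$ in its strip has base angle $\pi/2-s/2$.
\end{itemize}
The \emph{deviation} of one of these edges is its angle minus its base angle. It represents the corresponding variable, except on $BC$, where it represents $-v$.

A source is labelled $\pi/3$ or $\pi/3-\delta$, so that its deviation is its constant. The other edges with a base angle are free. Each outer edge is labelled by $\pi$ minus the base angles of the two rungs in its triangle. These labels are $\pi/3$, $\pi/6+s$, $\pi/2-s/2$ and $\pi/6+s/2$.

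\paragraph{Wires.}
Let $x_0,\dots,x_l$ be the deviations of the rungs of a strip. Its $i$-th triangle has angle sum $\pi+x_{i-1}+x_i$. Cap every second triangle. We attach the inequality $x_{i-1}+x_i<0$ to a capped triangle, and $x_{i-1}+x_i>0$ to an uncapped one.

Together, these inequalities say that the sequence $(-1)^ix_i$ is strictly monotone. It increases if the odd triangles are capped, and decreases if the even ones are. By choosing between these two cases and choosing the parity of $l$, we obtain any of the four relations $\pm x_0<\pm x_l$. We choose the one carried by the wire.

\paragraph{Nodes.}
Cap the triangle of each sum, and attach to it the inequality $x+y+z<0$. Put a block in the triangle of each curved node, and attach to it the condition $(u,v,w)\in\cN$.

Let $UVW$ be the triangle of a fork, with $x$ on $UV$, $y$ on $VW$ and $z$ on $WU$. Insert a vertex $O$. Label $OU$ and $OW$ by $\pi/4$. Leave $OV$ free, with base angle $5\pi/12$ and deviation $x'$. Cap the triangles $OUV$ and $OWU$. The cycles $UVW$, $OUV$ and $OVW$ have angle sums $\pi+x+y+z$, $\pi+x+x'$ and $\pi+y+x'$. We attach to them
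$$x+y+z<0,\qquad x+x'<0,\qquad y+x'>0 .$$
The last two inequalities can be solved for $x'$ exactly when $x<y$.

\medskip
This completes the construction of $(T,\lambda)$. Let $\mathcal S$ be the set of deviations of the free edges that satisfy all the attached conditions. By Lemma \ref{fibre}, $\mathcal S$ is a thickening of the solution set of the diagram. The additional variables lie between signed variables or constants of the diagram. So every deviation in $\mathcal S$ has absolute value at most $KM\delta<\delta_1$.

\subsection{Identification of the slice}

\begin{Pro}\label{slice}
Passing from angles to deviations identifies $\cA(T,\lambda)$ with $\mathcal S$.
\end{Pro}

\paragraph{Proof.}
Let $P\in\cP(T,\lambda)$. We assume nothing about its free angles. The conditions attached to uncapped triangles hold by (\ref{vertex}). Every other linear condition says that some $3$-cycle has sum less than $\pi$. This cycle is a capped triangle or the triangle of a fork. It has a cap inside, and the cap of a cone triangle outside, so Lemma \ref{circuit} applies. The conditions attached to blocks hold by Proposition \ref{block}. Hence the deviations belong to $\mathcal S$.

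Conversely, take a point of $\mathcal S$. Let $T_0$ be the triangulation made of $\Sigma$, the cones and the vertices $O$, without caps or blocks. All its angles are positive and acute, since the deviations are less than $s/3$. Let $\mathcal V$ consist of the uncapped triangles of the strips and the triangles $OVW$. Their angle sums exceed $\pi$. The other $3$-cycles of $T_0$ are of three kinds.
\begin{itemize}
\item The capped triangles of the strips, the triangles of sums and of forks, and the triangles $OUV$. Their sums are less than $\pi$ by the attached conditions.
\item The triangles of curved nodes. Their sums are $\pi-s+u-v+w<\pi$.
\item The triangles $OWU$ and the $3$-cycles through the apex of a cone. Each has two angles $\pi/4$ and one acute angle.
\end{itemize}
Lemma \ref{capped} gives a compact polyhedron with these angles. It has a right cap in place of each block. Proposition \ref{block} gives a polyhedron for each block, with a matching right cap. Gluing them on by Lemma \ref{glue}, we obtain a compact convex polyhedron of type $T$ with the required angles. $\diamond$

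\paragraph{Proof of Theorem \ref{main}.}
Apply Propositions \ref{standard}, \ref{planar} and \ref{slice} in turn. They show that $\cA(T,\lambda)$ is a thickening of $S$, and that the free angles are acute. The size of $T$ is linear in that of the diagram. Finally, $\cP(T,\lambda)\cong\cA(T,\lambda)$ by Theorem \ref{rh}. $\diamond$

\paragraph{Proof of Corollary \ref{cor}.}
A finite complex embeds in some $\R^k$ with a compact smooth regular neighbourhood. Choose a defining function for this neighbourhood, and approximate it in the $C^1$ sense on a large ball by a rational polynomial. Within the ball, this gives a basic open set of the same homotopy type.

Solvability of systems of strict quadratic inequalities is $\exists\R$-hard, because it includes the realizability of uniform oriented matroids of rank $3$ \cite{M,Sh}. Theorem \ref{main} reduces it to our problem.

Our problem is also in $\exists\R$. Take as unknowns unit spacelike normals for the faces and future timelike vectors for the vertices. Require the products to be zero for incident pairs and negative for the other pairs, and impose the angle conditions. Each chosen vector is then a simple vertex whose three edges lead to chosen vectors. So there are no other vertices, and the polyhedron has type $T$. $\diamond$

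\subsection{Angles given with a tolerance}

\paragraph{Proof of Theorem \ref{tol}.}
Membership in $\exists\R$ is seen as above. For hardness, let $\rho$ be a small rational multiple of $\pi$, depending only on $s$ and $\varepsilon$. Carry out the construction with $\delta$ so small that $KM\delta<\rho$. Give each edge a closed interval of length $2\rho$, as follows.
\begin{itemize}
\item For a free edge, the interval is centred at the base angle.
\item For an edge labelled $\theta$, it is $[\theta,\theta+2\rho]$ in four cases: a side of a capped triangle of a strip, an edge $OU$ of a fork, the edge $AD$ of a block, and an edge at the vertex $E$ of a block.
\item For every other edge labelled $\theta$, it is $[\theta-2\rho,\theta]$.
\end{itemize}
The midpoints belong to a finite set $\Theta'$ that does not depend on $S$. If $S\ne\emptyset$, any polyhedron of $\cP(T,\lambda)$ has its angles in these intervals.

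Conversely, let $P$ have its angles in these intervals. We show that the deviations of its free edges belong to $\mathcal S$, so that $S\neq\emptyset$.

Outside the blocks, the faces created by capping are still caps. So (\ref{vertex}) and Lemma \ref{circuit} give the same inequalities as before, for the actual angles of $P$. Each labelled edge occurs in at most one of the attached linear conditions. Its interval was chosen so that this condition remains true when the actual angle is replaced by the label.

Now consider a block. For small $\rho$, the determinant of $G_0$ is close to $\frac34-\cos^2s<0$, and the three coefficients of $z$ are positive. The angles at $E$ are at least $\pi/2$, so $\ip{z}{n_E}\ge0$. Lemma \ref{wall} gives $\tilde f>0$. At the base angles and the labels,
$$\frac{\partial\tilde f}{\partial a'}=-\frac{\sin\omega\cos s}{2}<0,\qquad
\frac{\partial\tilde f}{\partial b'}=2\kappa-\frac{\sin s}2>0,\qquad
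\frac{\partial\tilde f}{\partial c'}=\frac{\sqrt3}2(\sin s+2\kappa\cos s)>0 .$$
These signs persist throughout the intervals if $\rho$ is small. Since $a'\ge\omega$, $b'\le\pi/2$ and $c'\le\pi/3$, we get $f\ge\tilde f>0$. $\diamond$

\section{The Fuchsian case}

We now transfer the construction to higher genus. As in \cite{Rou}, a compact Fuchsian polyhedron is a convex polyhedral surface in $\HH^3$ with compact faces, on which a surface group preserving a plane acts with compact quotient. The group is not fixed in advance. The type of the polyhedron is the dual triangulation of the quotient, and $\cA(T,\lambda)$ is defined as before.

\paragraph{Proof of Theorem \ref{fuchs}.}
Let $(T,\lambda)$ be constructed from $S$ as in Section 4. Choose a cone triangle whose base is an outer edge labelled $\pi/3$. Its labels are $\pi/4,\pi/4,\pi/3$, and it is capped.

Let $T_1$ be a simplicial triangulation of the closed orientable surface of the given genus. Label one edge $\pi/3$ and all the others $\pi/4$. The exterior angles are then $2\pi/3$ on one edge and $3\pi/4$ on the rest. Their sum exceeds $2\pi$ on every simple cycle, and $\pi$ on every simple path with at least two edges. An edge joining two vertices of a triangle is a side of that triangle. So Theorem \ref{rousset} applies. Truncating the vertices of the resulting polyhedron \cite{Rou}, we get a compact Fuchsian polyhedron $P_1$ with a right cap for each triangle of $T_1$.

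Choose a triangle of $T_1$ with labels $\pi/4,\pi/4,\pi/3$, and cap all the others. Remove the cap of the chosen cone triangle of $T$, and form the connected sum along the two chosen triangles. The resulting labelled triangulation $(T',\lambda')$ has the same free edges as $(T,\lambda)$. We claim that $\cA(T',\lambda')$ is again identified with $\mathcal S$.

A point of $\mathcal S$ gives a polyhedron $P\in\cP(T,\lambda)$. Glue a copy of $P$ to $P_1$ along each cap in the chosen orbit, equivariantly. By Lemma \ref{glue}, any finite number of these gluings gives a convex set. So the full union is convex, and it is bounded by a Fuchsian polyhedron with the required type and angles.

Conversely, consider a Fuchsian polyhedron of type $T'$ whose angles extend $\lambda'$, and a lift of the disc coming from $T$. Condition (\ref{vertex}) and the first part of Proposition \ref{block} are local. The proof of Lemma \ref{circuit} uses only convexity and the fact that the $3$-cycle separates the surface, so it applies to the lift. The first half of the proof of Proposition \ref{slice} then shows that the deviations belong to $\mathcal S$. $\diamond$

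\section{Conclusion}

Uniqueness and existence behave very differently for compact hyperbolic polyhedra. The angles determine the polyhedron, but the set of possible angles has coordinate slices of every finite homotopy type. In particular, no change of variable on each angle separately makes all the sets $\cA(T)$ convex. Nor can any description of these sets allow one to test in polynomial time whether they meet a given box, unless $\mathrm P=\exists\R$. All of this comes from Andreev's inequalities and from one further phenomenon, the collapse of an edge between two finite vertices next to an obtuse angle.

Our results are obstructions, and they do not give a description of $\cA(T)$. We leave two questions open. The first is the complexity of deciding whether one exactly given vector belongs to $\cA(T)$. The second is whether universality persists when only right angles may be prescribed.

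\begin{thebibliography}{99}

\bibitem{And} E. M. Andreev, \emph{On convex polyhedra in Lobachevskii spaces}, Mat. Sb. 81 (1970), 445--478.

\bibitem{BB} X. Bao and F. Bonahon, \emph{Hyperideal polyhedra in hyperbolic 3-space}, Bull. Soc. Math. France 130 (2002), 457--491.

\bibitem{D1} R. D\'{\i}az, \emph{Non-convexity of the space of dihedral angles of hyperbolic polyhedra}, C. R. Acad. Sci. Paris S\'er. I 325 (1997), 993--998.

\bibitem{D2} R. D\'{\i}az, \emph{A generalization of Andreev's theorem}, J. Math. Soc. Japan 58 (2006), 333--349.

\bibitem{DKMR} M. G. Dobbins, L. Kleist, T. Miltzow and P. Rz\k{a}\.zewski, \emph{Completeness for the complexity class $\forall\exists\mathbb R$ and area-universality}, arXiv:1712.05142.

\bibitem{LX} S. Li and X. Xiang, \emph{Global dihedral rigidity of compact convex polyhedra in hyperbolic three-space}, arXiv:2612.26694.

\bibitem{LMM} A. Lubiw, T. Miltzow and D. Mondal, \emph{The complexity of drawing a graph in a polygonal region}, arXiv:1802.06699.

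\bibitem{MS} T. Miltzow and R. F. Schmiermann, \emph{On classifying continuous constraint satisfaction problems}, TheoretiCS 3 (2024), article 10.

\bibitem{M} N. E. Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. 1346, Springer, 1988, 527--543.

\bibitem{RZ} J. Richter-Gebert and G. M. Ziegler, \emph{Realization spaces of 4-polytopes are universal}, Bull. Amer. Math. Soc. 32 (1995), 403--412.

\bibitem{Riv} I. Rivin, \emph{A characterization of ideal polyhedra in hyperbolic 3-space}, Ann. of Math. 143 (1996), 51--70.

\bibitem{RH} I. Rivin and C. D. Hodgson, \emph{A characterization of compact convex polyhedra in hyperbolic 3-space}, Invent. Math. 111 (1993), 77--111.

\bibitem{RHD} R. K. W. Roeder, J. H. Hubbard and W. D. Dunbar, \emph{Andreev's theorem on hyperbolic polyhedra}, Ann. Inst. Fourier 57 (2007), 825--882.

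\bibitem{Rou} M. Rousset, \emph{Sur la rigidit\'e de poly\`edres hyperboliques en dimension 3 : cas de volume fini, cas hyperid\'eal, cas fuchsien}, Bull. Soc. Math. France 132 (2004), 233--261; arXiv:math/0211280.

\bibitem{Sh} P. W. Shor, \emph{Stretchability of pseudolines is NP-hard}, in Applied Geometry and Discrete Mathematics, DIMACS Ser. 4, Amer. Math. Soc., 1991, 531--554.

\bibitem{U} A. Ushijima, \emph{A volume formula for generalised hyperbolic tetrahedra}, in Non-Euclidean Geometries, Springer, 2006, 249--265.

\bibitem{Z} Z. Zhou, \emph{Generalizing Andreev's theorem via circle patterns}, arXiv:2308.14386.

\end{thebibliography}
\end{document}
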